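\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[a4paper,total={6in,9in}]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\hau}{\mathcal H}
\renewcommand{\d}{\,{\mathrm d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Unique continuation and Courant nodal domain theorem\\ in Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the unique continuation property for the Laplacian in Alexandrov spaces of any finite dimension: a non-trivial solution of $|\Delta u|\le\Lambda(|u|+|\nabla u|)$ in a connected open set cannot vanish on an open subset, nor even on a set of positive measure. It follows that the Courant nodal domain theorem holds in these spaces for every eigenvalue. Both results are new already for convex hypersurfaces of the Euclidean space. The main tool is a Carleman estimate for possibly discontinuous metrics whose derivatives are dominated by the Hessian of a convex function.
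\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The nodal domains of a continuous function $u$ are the connected components of $\{u\ne0\}$. The theorem of Courant \cite{Co} says that a $k$-th eigenfunction of the Laplacian has at most $k$ of them. Its proof is variational except for one step, which uses the \emph{weak unique continuation property}: an eigenfunction cannot vanish on a non-empty open set. This property holds for Lipschitz Riemannian metrics \cite{AKS,GL} and, in dimension two, for measurable uniformly elliptic ones (see \cite{Ale}). From dimension three on, it can fail for coefficients that are H\"older continuous with every exponent below one \cite{Pl,Mi,Ma}.

In non-collapsed RCD spaces De Ponti, Farinelli and Violo \cite{DFV} proved the asymptotic bound of Pleijel, which gives the Courant bound for all but finitely many eigenvalues. They observed that, for lack of unique continuation, the Courant theorem itself was unknown even in Alexandrov spaces. The goal of this paper is to settle both questions in all finite dimensional Alexandrov spaces.

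Throughout, an Alexandrov space is a complete geodesic space $(\X,\sfd)$ with curvature bounded below in the sense of triangle comparison. It has dimension $n\ge2$, it may have boundary, and it is endowed with the Hausdorff measure $\hau^n$. We say that $u$ \emph{vanishes to infinite order} at $x$ if $\|u\|_{L^2(B_r(x))}=O(r^k)$ as $r\to0$, for every $k$.

\begin{theorem}[Unique continuation in Alexandrov spaces]\label{thm:uc}
Let $\X$ be an $n$-dimensional Alexandrov space and let $\Omega\subset\X$ be open and connected. Let $u\in W^{1,2}_{\rm loc}(\Omega)$, $u\not\equiv0$, satisfy $\Delta u\in L^2_{\rm loc}(\Omega)$ and
\begin{equation}\label{eq:ineq}
|\Delta u|\le\Lambda\,(|u|+|\nabla u|)\quad\text{a.e.\ in }\Omega,\qquad\text{with }\Lambda\in L^\infty_{\rm loc}(\Omega).
\end{equation}
Then $\hau^n(\{u=0\})=0$. In particular $u$ does not vanish on any non-empty open set. Moreover there is a set $\X_0\subset\X$ of full measure, depending only on $\X$, such that $u$ does not vanish to infinite order at any point of $\X_0\cap\Omega$.
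\end{theorem}

The Dirichlet Laplacian of a bounded open set and the Neumann Laplacian of a bounded uniform domain have discrete spectrum and continuous eigenfunctions \cite[Sections 2.3 and 3]{DFV}. We list the eigenvalues with multiplicity, starting from $k=1$. As in \cite{DFV}, $M^{\mathcal D}_\Omega(k)$ and $M^{\mathcal N}_\Omega(k)$ denote the supremum of the number of nodal domains over the eigenfunctions of the $k$-th Dirichlet, respectively Neumann, eigenvalue.

\begin{theorem}[Courant theorem in Alexandrov spaces]\label{thm:courant}
Let $\X$ be an $n$-dimensional Alexandrov space and let $\Omega\subset\X$ be open, bounded and connected. Then $M^{\mathcal D}_\Omega(k)\le k$ for every $k\ge1$. If $\Omega$ is a uniform domain, then also $M^{\mathcal N}_\Omega(k)\le k$ for every $k\ge1$.
\end{theorem}

If $\X$ is compact we can choose $\Omega=\X$. Since the boundary of a convex body, with its intrinsic distance, is an Alexandrov space \cite[Section 10.2]{BBI}, we obtain in particular the following.

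\begin{cor}\label{cor:compact}
Let $\X$ be a compact $n$-dimensional Alexandrov space, for instance the boundary of an arbitrary convex body in $\R^{n+1}$. Then every eigenfunction of the $k$-th eigenvalue of the Laplacian has at most $k$ nodal domains, and its zero set is $\hau^n$-negligible.
\end{cor}

The closest previous results are the following. Deng and Zhao \cite{DZ1,DZ2} proved weak unique continuation in $\mathrm{RCD}(K,2)$ spaces by means of isothermal coordinates. They also showed that harmonic functions on $\mathrm{RCD}(K,4)$ spaces can vanish to infinite order at a point. Honda and Lu \cite{HL} obtained unique continuation, also for the wave operator, in RCD spaces whose regular part is an open Lipschitz Riemannian manifold. Neither approach applies to a general Alexandrov space of dimension $n\ge3$. Its singular points can be dense \cite{OS}, and in that case the metric tensor is discontinuous on a dense set in every chart. To our knowledge Theorems \ref{thm:uc} and \ref{thm:courant} are new for every $n\ge3$. Our proof relies on the semiconcavity of distance functions, and we make no claim about general RCD spaces.

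\medskip
Let us describe the proof, which has three steps.

The first is geometric (Section \ref{sec:control}). Perelman \cite{Per} showed that in distance coordinates the metric tensor $g$ has bounded variation (see also \cite{AB}). We need directional information on its derivative, and we prove that there is a \emph{convex} function $f$, with small Lipschitz constant, such that
\[
|\partial_Wg(V,V)|\le|V|\,(\partial_V^2f+\partial_W^2f),\qquad\forall\,V,W\in\R^n,
\]
as measures. Informally, the Christoffel symbols satisfy $|\Gamma(V,V)|\le C\,D^2f(V,V)$.

The second step is the core of the argument (Section \ref{sec:local}). Consider an ellipsoid on which $f$ differs from an affine function by a small multiple of $1/\tau$, and conjugate the Laplacian by a linear exponential weight of slope $\tau$. We show that the resulting operator is a small perturbation of one with constant coefficients, \emph{uniformly in the shape of the ellipsoid}. Uniformity is essential: near a singular edge the ellipsoid is extremely thin, and the oscillation of $g$ on it does not tend to zero as $\tau\to\infty$. The norms are of the type introduced by H\"ormander \cite{Ho2}, and are close to those used by Haberman and Tataru \cite{HT} for the Calder\'on problem.

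In the third step (Section \ref{sec:carleman}) the local estimates are glued into a Carleman estimate. The weight is a regularization of $f$ by a logarithmic Laplace transform, whose Hessian selects exactly the ellipsoids of the second step. Here we borrow from convex optimization the notion of self-concordance \cite{NN} and its link with log-concave measures \cite{BE}. The use of linear weights on convex sets and of conformal maps in unique continuation goes back to Wolff \cite{Wo}, and weights convexified according to the coefficients appear in \cite{KT}.

\section{Preliminaries}\label{sec:pre}
In $\R^n$ we write $B_r=B_r(0)$, and $\|\cdot\|$ is the $L^2$ norm. For a positive definite matrix $g$ we set $|V|_g:=g(V,V)^{1/2}$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Alexandrov spaces}
We refer to \cite{BGP,BBI} for the general theory. An $n$-dimensional Alexandrov space $(\X,\sfd,\hau^n)$ is a non-collapsed RCD space \cite{Pet2,ZZ}, and we use the Sobolev spaces and the Dirichlet and Neumann Laplacians as defined in \cite[Section 2.1]{DFV}. We write $\Delta u=w\in L^2_{\rm loc}(\Omega)$ if $\int\nabla u\cdot\nabla\varphi=-\int w\varphi$ for all Lipschitz $\varphi$ compactly supported in $\Omega$. A point is \emph{regular} if its tangent cone is $\R^n$. Geodesics are always minimizing, and $\rho_q:=\sfd(q,\cdot)$. We will use these facts.

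\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} The regular points have full measure and lie outside the closed set $\partial\X$. The non-regular points of $\X\setminus\partial\X$ have Hausdorff dimension at most $n-2$ \cite{BGP,OS}. A geodesic joining two regular points consists of regular points \cite{Pet1}.
\item\label{A2} If $m$ is the midpoint of a geodesic from $y$ to $z$ which stays at distance at least $R\in(0,1]$ from $q$, then $\rho_q(m)\ge\frac12(\rho_q(y)+\rho_q(z))-C\sfd(y,z)^2/R$. The constant depends only on the curvature bound.
\item\label{A3} Fix $q\in\X$ and a null set $S$. For a.e.\ $x$ the geodesic from $x$ to $q$ is unique \cite{OS} and spends zero time in $S$. The latter follows from Fubini's theorem, because by triangle comparison each geodesic homothety centered at $q$ has Lipschitz inverse on bounded sets.
\end{enumerate}

Consider a chart with bi-Lipschitz constant close to one, and identify its domain with an open subset of $\R^n$. For a.e.\ $x$ there is a positive definite matrix $g(x)$, the \emph{metric tensor}, such that $\sfd(x,x+y)=|y|_{g(x)}+o(|y|)$. Moreover $\hau^n=\sqrt{\det g}\d x$, and the energy of $u$ is $\int A\nabla u\cdot\nabla u\d x$, where
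\begin{equation}\label{eq:A}
A:=\sqrt{\det g}\;g^{-1}
\end{equation}
(see \cite{OS,Ki,KMS}). In coordinates $\nabla$, $\dv$ and $\Delta$ always denote the Euclidean operators. Thus \eqref{eq:ineq} locally takes the form
\begin{equation}\label{eq:coord}
|\dv(A\nabla u)|\le\Lambda(|u|+|\nabla u|)
\end{equation}
with a constant $\Lambda$, and distance functions satisfy $g^{-1}(\nabla\rho_q,\nabla\rho_q)=1$ a.e.

A Lipschitz curve which spends zero time in the set where $g$ is undefined has length $\int|\gamma'|_g$. Applying this to almost every segment and, by \ref{A3}, to almost every geodesic, we get for any constant matrix $g_0$ and small $s$
\begin{equation}\label{eq:frozen}
|g-g_0|\le s\ \text{ a.e.\ in }B_{4r}(x)\quad\Longrightarrow\quad\sfd(y,z)=(1+O(s))|y-z|_{g_0},\quad\forall\,y,z\in B_r(x).
\end{equation}

\subsection{Convex functions, BV functions and log-concave measures}
For the first two items we refer to \cite{RW,AFP}.
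\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} A convex function $f$ is differentiable outside a set which is $\sigma$-finite with respect to $\hau^{n-1}$. Relative to the set where it exists, $\nabla f$ is continuous and a.e.\ differentiable. Its derivative is a.e.\ symmetric and gives the second order Taylor expansion of $f$. If convex functions $f_j$ converge pointwise to $f$, if $y_j\to y$ and if $f$ is differentiable at $y$, then any subgradients of $f_j$ at $y_j$ converge to $\nabla f(y)$.
\item\label{B2} The derivative of a BV map is the sum of an absolutely continuous part, a Cantor part and a jump part. The Cantor part vanishes on sets which are $\sigma$-finite with respect to $\hau^{n-1}$, and it obeys the usual chain rule. Its density with respect to its total variation has rank one, by Alberti's theorem \cite{Alb}.
\item\label{B3} A log-concave probability density $\varrho$ on $\R^n$ with mean zero and identity covariance satisfies $\varrho(p)\le Ce^{-c|p|}$ and $\sup\varrho\ge c$, with constants depending only on $n$ (see \cite[Section 5]{LV} and \cite{KS}). In particular its third moments and its maximum points are bounded in terms of $n$.
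\end{enumerate}
Finally we recall an inequality of H\"ormander \cite[Chapter II]{Ho1}. For every complex polynomial $P$ of degree at most two,
\begin{equation}\label{eq:hormander}
\sum_{|\alpha|\le2}\|(\partial^\alpha P)\,\hat w\|\le C\|P\,\hat w\|,\qquad\forall\,w\in C_c^\infty(B_3),
\end{equation}
where $C$ depends only on $n$, and not on $P$.

\section{Convex control of the metric tensor}\label{sec:control}

\begin{definition}[Controlled metrics]
A measurable field $g$ of positive definite matrices on a ball $U\subset\R^n$ is \emph{$\eps$-controlled} if $|g-I|\le\eps$ a.e.\ and there is a convex $\eps$-Lipschitz function $f$ on $U$ such that, in the sense of distributions,
\begin{equation}\label{eq:control}
\pm\,\partial_Wg(V,V)\le|V|\,(\partial^2_Vf+\partial^2_Wf),\qquad\forall\,V,W\in\R^n.
\end{equation}
\end{definition}

This notion is invariant under rigid motions and under the scaling $g(t\,\cdot)$, $f(t\,\cdot)/t$. Being linear in $(g,f)$, condition \eqref{eq:control} is also preserved by mollification. If $g$ and $f$ are smooth, replacing $W$ by $tW$ and optimizing in $t$ gives
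\begin{equation}\label{eq:control2}
|\partial_Wg(V,V)|\le2|V|\,(\partial_V^2f)^{1/2}(\partial_W^2f)^{1/2}.
\end{equation}
This section is devoted to the following result.

\begin{theorem}\label{thm:control}
Let $p$ be a regular point of an $n$-dimensional Alexandrov space and let $\eps>0$. Then some neighbourhood of $p$ has a bi-Lipschitz chart onto a ball $U\subset\R^n$ in which the metric tensor is $\eps$-controlled. Moreover for a.e.\ $x\in U$ there is $K_x$ such that
\begin{equation}\label{eq:pointlip}
|g(y)-g(x)|\le K_x|y-x|,\qquad\text{for a.e.\ }y\in U.
\end{equation}
\end{theorem}

We begin with a quantitative version of Perelman's construction \cite{Per}.

\begin{lemma}\label{lem:chart}
For every $\delta>0$ there are a chart around $p$, a ball $U$ in this chart centered at $p$, and a convex $\delta$-Lipschitz function $f$ on $U$, such that $|g-I|\le\delta$ and the following hold.
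\begin{enumerate}[label=\roman*)]
\item If $m$ is the midpoint of a geodesic joining $y,z\in U$, then
\begin{equation}\label{eq:midpoint}
\Big|m-\frac{y+z}2\Big|\le\frac{f(y)+f(z)}2-f\Big(\frac{y+z}2\Big).
\end{equation}
\item If $\sfd(x,q)\ge R$ with $R\in(0,1]$, then $\rho_q-2f-CR^{-1}|\cdot|^2$ is concave in $U\cap B_{R/8}(x)$.
\item There are finitely many functions $\rho_a$ with $C_nf\pm\rho_a$ convex, and a smooth Lipschitz map $\mathcal G$, such that $g=\mathcal G((\nabla\rho_a)_a)$ a.e. Here $C_n$ and $\mathcal G$ depend only on $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi_a$ be the $n(n+1)/2$ unit vectors $e_k$ and $(e_k+e_l)/\sqrt2$, $k<l$, numbered so that $\xi_k=e_k$ for $k\le n$. Since $p$ is regular, there are points $q_a^\pm$ whose comparison angles at $p$ differ by less than $\delta'$ from the angles between the corresponding vectors $\mp\xi_a$. Below $o(1)$ refers to $\delta'\to0$, while $K$ denotes constants that may depend on these points.

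Set $\rho^\pm_a:=\rho_{q_a^\pm}-\rho_{q_a^\pm}(p)$. The map $(\rho_1^+,\dots,\rho_n^+)$ is a $(1+o(1))$-bi-Lipschitz chart near $p$ \cite[Sections 5 and 9]{BGP}. At points close to $p$, the angles between the geodesics to the points $q^\pm_a$ are still within $o(1)$ of the Euclidean ones. Indeed the lower bounds follow from angle comparison. The upper bounds then follow by inserting the opposite point, because the three angles formed by three directions add up to at most $2\pi$. By the first variation formula we get, a.e.\ in the chart,
\[
g=I+o(1),\qquad\nabla\rho_a^\pm=\pm\xi_a+o(1).
\]
In particular $F:=-\sum_a(\rho_a^++\rho_a^-)$ is $o(1)$-Lipschitz near $p$.

Let $y,z$ be close to $p$, let $m$ be as in $i)$ and put $w:=(y+z)/2$. By \ref{A2} each of the numbers $\rho_a^\pm(m)-\frac12(\rho_a^\pm(y)+\rho_a^\pm(z))$ is at least $-K|y-z|^2$. Their sum is $\frac12(F(y)+F(z))-F(m)$, and the coordinates of $m-w$ are among them. Hence
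\[
|m-w|\le\tfrac12(F(y)+F(z))-F(m)+K|y-z|^2.
\]
Since $F(m)\ge F(w)-\frac12|m-w|$, we obtain \eqref{eq:midpoint} with $f:=2F+K|\cdot|^2$. In particular $f$ is convex. As $\rho_q$ is $2$-Lipschitz in coordinates, $\rho_q(w)\ge\rho_q(m)-2|m-w|$. So $ii)$ follows from \ref{A2} and \eqref{eq:midpoint}.

Set $\rho_a:=\rho_a^+$. By $ii)$ all the functions $\rho_a^\pm-2f-K|\cdot|^2$ are concave near $p$. Moreover $-\rho_a$ is the sum of $F$ and of all the other functions $\rho_b^\pm$. Therefore $C_nf\pm\rho_a$ is convex, once we increase the coefficient of $|\cdot|^2$ in $f$, which preserves $i)$ and $ii)$. The matrices $\xi_a\otimes\xi_a$ form a basis of the symmetric matrices. Thus the linear equations $g^{-1}(\nabla\rho_a,\nabla\rho_a)=1$ determine $g$ as a smooth function of the vectors $\nabla\rho_a$, which proves $iii)$. Taking first $\delta'$ and then $U$ small enough, $f$ is $\delta$-Lipschitz.
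\end{proof}

By $iii)$, wherever $f$ is differentiable so are the functions $\rho_a$. On this set we define $g$ by the formula in $iii)$, and there it is continuous. Moreover $g$ is locally BV with $|Dg|\le C|D^2f|$.

Fix a countable dense set $\mathcal Q\subset U$. Let $U'$ be the set of points of $U\setminus\mathcal Q$ at which $f$ and all the functions $\rho_q$, $q\in\mathcal Q$, are differentiable. By $ii)$, \ref{B1} and \ref{B2}, the set $U\setminus U'$ is negligible for the Lebesgue measure and for the Cantor part of any BV map.

\begin{lemma}\label{lem:directions}
For every $x\in U'$ the vectors $V_q:=g(x)^{-1}\nabla\rho_q(x)$, $q\in\mathcal Q$, form a dense subset of the unit sphere of $g(x)$.
\end{lemma}

\begin{proof}
They are unit vectors, by the eikonal equation and the continuity of $g$ and $\nabla\rho_q$ at $x$. Given $V$ with $|V|_{g(x)}=1$, choose $t_j\downarrow0$ and $q_j=x-t_jV+o(t_j)$ in $\mathcal Q$. By $ii)$ the functions
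\[
y\mapsto t_j^{-1}\rho_{q_j}(x+t_jy)-2t_j^{-1}\big(f(x+t_jy)-f(x)-t_j\nabla f(x)\cdot y\big)-C|y|^2
\]
are concave in a fixed ball around the origin. By \eqref{eq:frozen} they converge to $|y+V|_{g(x)}-C|y|^2$. By \ref{B1} their gradients at the origin converge, that is $V_{q_j}\to V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:control}]
Take the chart of Lemma \ref{lem:chart}. By $iii)$ and \ref{B1}, $g$ is a.e.\ differentiable relative to its domain, which gives \eqref{eq:pointlip}. We prove \eqref{eq:control} with $Cf$ in place of $f$, where $C=C(n)$; it then suffices to take $\delta$ small. We check the inequality separately on the three mutually singular parts of the derivatives.

\medskip\noindent\textsc{Absolutely continuous part.}
At a.e.\ $x\in U'$ the maps $g$, $\nabla f$ and all the $\nabla\rho_q$, $q\in\mathcal Q$, are differentiable. Let $\Gamma$ be the Christoffel symbol computed from the derivative of $g$ at $x$, and set $b:=-g^{-1}\nabla\rho_q$. Differentiating the eikonal equation at $x$ and using the symmetry of $D^2\rho_q(x)$ gives, as in the smooth case, $Db(x)\,b(x)=-\Gamma(V_q,V_q)$.

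By \ref{A3}, for a.e.\ $x$ the unit speed geodesic $\gamma$ from $x$ to $q$ lies in $U'$ for a.e.\ small $t$. For a.e.\ such $t$ we have $|\gamma'|_g=1$ and $\nabla\rho_q\cdot\gamma'=-1$, hence $\gamma'=b(\gamma)$. Integrating,
\[
\gamma(t)=x-tV_q-\tfrac12t^2\,\Gamma(V_q,V_q)+o(t^2).
\]
Apply \eqref{eq:midpoint} with $y=x$, $z=\gamma(t)$ and $m=\gamma(t/2)$, divide by $t^2/8$ and let $t\to0$. This gives $|\Gamma(V,V)|\le D^2f(x)(V,V)$ for $V=V_q$, and then for all $V$ by Lemma \ref{lem:directions}. By polarization $2|\Gamma(V,W)|\le D^2f(V,V)+D^2f(W,W)$. We conclude because $\partial_Wg(V,V)=2g(\Gamma(V,W),V)$.

\medskip\noindent\textsc{Cantor part.}
Let $\mu$ be the total variation of the Cantor part of $D^2f$. The Cantor part of $\partial_Wg$ has a density $\dot g_W$ with respect to $\mu$. Apply Alberti's theorem to $(\nabla f,\nabla\rho_q)$ in $U\setminus\{q\}$ and recall that Hessians are symmetric. We find that, $\mu$-a.e., the Radon--Nikodym derivatives of $D^2f$ and $D^2\rho_q$ with respect to $\mu$ are $\nu\otimes\nu$ and $c_q\,\nu\otimes\nu$, for a unit vector $\nu$ and real numbers $c_q$. By $ii)$ we have $c_q\le2$. The chain rule applied to the eikonal equation yields
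\[
\dot g_W(V_q,V_q)=2c_q\,(\nu\cdot W)(\nu\cdot V_q),\qquad\forall\,q\in\mathcal Q.
\]
Orient $\nu$ so that $\nu\cdot W\ge0$. By Lemma \ref{lem:directions}, for $|V|_g=1$ we get
\[
\dot g_W(V,V)\le4|\nu\cdot W||\nu\cdot V|\ \text{ if }\nu\cdot V\ge0,\qquad
\dot g_W(V,V)\ge-4|\nu\cdot W||\nu\cdot V|\ \text{ if }\nu\cdot V\le0.
\]
Since $\dot g_W(V,V)$ is even in $V$, both inequalities hold for every unit $V$. By homogeneity $|\dot g_W(V,V)|\le C|V|\big((\nu\cdot V)^2+(\nu\cdot W)^2\big)$ for all $V$, as required.

\medskip\noindent\textsc{Jump part.}
Let $J$ be the jump set of $\nabla f$, with normal $\nu$. At $\hau^{n-1}$-a.e.\ $x\in J$ the maps $\nabla f$ and $\nabla\rho_a$ have one-sided approximate limits. The jump of $\nabla f$ is $\lambda\nu$ with $\lambda>0$, and the traces of $g$ satisfy $|g^+-g^-|\le C\lambda$. By \ref{A1} we may also assume that $x$ is regular.

By \ref{B1} and $iii)$, as $t\to0$ the fields $g(x+t\,\cdot)$ converge to $g^\pm$ locally uniformly in the open half-spaces $\{\pm y\cdot\nu>0\}$. Along a sequence, the distances $\sfd(x+ty,x+tz)/t$ converge locally uniformly to a distance $\sfd_\infty$ on $\R^n$. The space $(\R^n,\sfd_\infty)$ is isometric to the tangent cone at $x$, which is Euclidean. By \eqref{eq:frozen}, in each open half-space $\sfd_\infty$ is locally induced by $g^\pm$. Hence a line parallel to $\nu^\perp$ in one of the half-spaces is locally minimizing. It is then globally minimizing, because the space is Euclidean. So for $V\perp\nu$ we have $\sfd_\infty(y,y+V)=|V|_{g^\pm}$ whenever $\pm y\cdot\nu>0$. Letting $y\to0$ shows that $g^+=g^-$ on $\nu^\perp$. It follows that
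\[
|(\nu\cdot W)(g^+-g^-)(V,V)|\le C\lambda|V|\,|\nu\cdot V||\nu\cdot W|,\qquad\forall\,V,W\in\R^n.
\]
This implies the desired inequality, since the jump part of $D^2f$ has density $\lambda\,\nu\otimes\nu$ on $J$.
\end{proof}

\section{A uniform estimate on ellipsoids}\label{sec:local}
In this section all constants depend only on $n$. We fix parameters
\[
\tau\ge1,\qquad0<\eta\le1,\qquad h:=\eta/\tau,\qquad r_1,\dots,r_n\ge1/\tau,\qquad a\in\R^n\text{ with }|a|\le4\tau.
\]
We set $r:=\min_ir_i$, $T:={\rm diag}(r_1,\dots,r_n)$ and $E_s:=T(B_s)$. We assume that $g$ and $f$ are smooth in $E_4$, that $f$ is convex, that \eqref{eq:control} holds, and that
\begin{equation}\label{eq:setting}
g(0)=I,\qquad\tfrac12I\le g\le2I,\qquad|\partial_if|\le h/r_i\quad\text{in }E_4,\quad i=1,\dots,n.
\end{equation}
With $A$ as in \eqref{eq:A} and $\nabla_a:=\nabla-a$, consider the conjugated operator
\[
Lv:=e^{a\cdot x}\dv\big(A\nabla(e^{-a\cdot x}v)\big)=\nabla_a\cdot(A\nabla_av).
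\]
For $\zeta\in\C^n$ write $\zeta\cdot\zeta:=\sum_i\zeta_i^2$, and define
\[
\omega(\zeta):=|\zeta\cdot\zeta|+\sum_i\frac{|\zeta_i|}{r_i}+\sum_i\frac1{r_i^2},\qquad
\|v\|_\pm^2:=\int\omega(\xi+ia)^{\pm1}|\hat v(\xi)|^2\d\xi.
\]
These two norms are dual to each other. They are equivalent, though not uniformly, to those of $H^{\pm1}(\R^n)$, and they do not change if $a$ is replaced by $-a$.

\begin{theorem}[Local estimate]\label{thm:local}
There are $\eta_0\in(0,1)$ and $C$, depending only on $n$, such that for $\eta\le\eta_0$
\[
C^{-1}\|v\|_+\le\|Lv\|_-\le C\|v\|_+,\qquad\forall\,v\in H^1(\R^n)\text{ with }\supp v\subset E_2.
\]
\end{theorem}

We will repeatedly use the elementary inequalities
\begin{align}
|\zeta|^2&\le|\zeta\cdot\zeta|+2|{\rm Im}\,\zeta|^2,\label{eq:zeta}\\
\omega(\zeta+\theta)&\le C(1+|T\theta|)^2\,\omega(\zeta),\qquad\forall\,\zeta,\theta\in\C^n.\label{eq:temperate}
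\end{align}
By Minkowski's inequality the second one implies that, for $\chi\in C_c^\infty(B_4)$,
\begin{equation}\label{eq:multiplier}
\|\chi(T^{-1}\cdot)\,v\|_\pm\le C\|\chi\|_{C^{n+2}}\|v\|_\pm.
\end{equation}

We draw two consequences from \eqref{eq:control}. The first is an anisotropic bound on the oscillation of the coefficients.

\begin{lemma}\label{lem:osc}
Let $x\in E_3$ and let $b$ be either $g^{-1}(x)-I$ or $A(x)-I$. Then $|b|\le Ch/r\le C\eta$, and for every complex symmetric matrix $Z$
\begin{equation}\label{eq:osc}
\Big|\sum_{i,j}b_{ij}Z_{ij}\Big|\le C\Big(\eta|\tr Z|+h\sum_{i,j}\frac{|Z_{ij}|}{r_i}+\frac{h^2}{r^2}|Z|\Big).
\end{equation}
Moreover
\begin{equation}\label{eq:symbol}
\Big|\sum_{i,j}g^{ij}(x)\zeta_i\zeta_j\Big|\le C\omega(\zeta),\qquad\text{whenever }|{\rm Im}\,\zeta|\le4\tau.
\end{equation}
\end{lemma}

\begin{proof}
Let $|T^{-1}V|=1$. For $s,t\in[0,1]$ let $G(s,t)$ be the value of $g(V,V)$ at the point $sx+tV\in E_4$, and let $k(s,t):=f(sx+tV)$. By \eqref{eq:setting} we have $|k_s|+|k_t|\le Ch$. Hence $\int_0^1k_{ss}\d s\le Ch$ for every $t$, and $\int_0^1k_{tt}\d t\le Ch$ for every $s$. By \eqref{eq:control}, $|G_t|\le2|V|k_{tt}$ and $|G_s|\le|V|(k_{ss}+k_{tt})$. Integrate along the path $(0,0)\to(0,t)\to(1,t)\to(1,0)$ and average in $t$. We find $|G(1,0)-G(0,0)|\le Ch|V|$. By homogeneity
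\[
|(g(x)-I)(V,V)|\le Ch|V||T^{-1}V|,\qquad\forall\,V\in\R^n.
\]
Therefore $|g_{ij}-\delta_{ij}|\le Ch(r_i^{-1}+r_j^{-1})$. It follows that
\[
|g^{ij}-\delta_{ij}|\le Ch(r_i^{-1}+r_j^{-1})+Ch^2r^{-2},\qquad|\sqrt{\det g}-1|\le Ch/r.
\]
Since $A-I=(\sqrt{\det g}-1)I+\sqrt{\det g}\,(g^{-1}-I)$, we get the bound on $|b|$ and \eqref{eq:osc}. Finally \eqref{eq:symbol} follows from \eqref{eq:osc} with $Z=\zeta\otimes\zeta$ if $|\zeta|\le8\tau$, and from \eqref{eq:zeta} otherwise.
\end{proof}

Fix $\chi_0\in C_c^\infty(B_3)$ equal to one on $B_2$, with $0\le\chi_0\le1$, and set $M:=\chi_0(T^{-1}\cdot)(A-I)$. For $Q_0\ge r^{-2}$ and a bounded function $b$ define the translation invariant seminorm
\[
[b]_{Q_0}:=\sup\big\{\|bv\|\ :\ \|v\|=1,\ \supp\hat v\subset\{\xi:|\xi_i|\le Q_0r_i\text{ for all }i\}\big\}.
\]
The second consequence of \eqref{eq:control} is that $M$ is H\"older continuous of exponent $1/2$ in this seminorm.

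\begin{lemma}\label{lem:holder}
For every $y\in\R^n$ we have $[M(\cdot+y)-M]_{Q_0}\le ChQ_0^{1/2}|T^{-1}y|^{1/2}$.
\end{lemma}

\begin{proof}
Set $\mu_j:=\mathbf 1_{E_3}(\partial_j^2f+hr_j^{-2})$ and $\mu:=\sum_j\mu_j$. By \eqref{eq:setting}, the integral of $\mu_j$ along any line parallel to $e_j$ is at most $Ch/r_j$. From \eqref{eq:control2} we get $|\partial_jA|\le C(\partial_j^2f)^{1/2}(\Delta f)^{1/2}$. Together with $|A-I|\le Ch/r$ this gives $|\partial_jM|\le C\mu_j^{1/2}\mu^{1/2}$. By the Cauchy--Schwarz inequality, for $t>0$,
\begin{equation}\label{eq:difference}
|M(x+te_j)-M(x)|^2\le\frac{Ch}{r_j}\int_0^t\mu(x+se_j)\d s.
\end{equation}
Let $v$ be as in the definition of $[\,\cdot\,]_{Q_0}$. Bernstein's inequality in the variable $x_k$ gives $\sup_{x_k}|v|^2\le CQ_0r_k\int|v|^2\d x_k$. Hence $\int\mu_k(\cdot+se_j)|v|^2\le ChQ_0$ for all $k$ and $s$. Summing in $k$ and using \eqref{eq:difference}, we obtain
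\[
[M(\cdot+te_j)-M]_{Q_0}^2\le Ch^2Q_0\,t/r_j.
\]
The general case follows from translation invariance and the triangle inequality.
\end{proof}

We can now show that $M$ is a small perturbation.

\begin{prop}\label{prop:bilinear}
The form $\mathcal B(v,z):=\int M\nabla_av\cdot\nabla_{-a}\bar z$ satisfies
\[
|\mathcal B(v,z)|\le C\eta\|v\|_+\|z\|_+,\qquad\forall\,v,z\in H^1(\R^n).
\]
\end{prop}

\begin{proof}
For $Q\in2^{\mathbb Z}$ let $v_Q$ be obtained by restricting $\hat v$ to $\{Q/2<\omega(\xi+ia)\le Q\}$, and likewise for $z$. Then $\|v\|_+^2$ is comparable to $\sum_QQ\|v_Q\|^2$, and $v_Q=0$ unless $Q\ge r^{-2}$.

On the spectrum of $\sum_{Q>\tau^2}v_Q$ and $\sum_{Q>\tau^2}z_Q$ we have $|\xi\pm ia|^2\le C\omega(\xi+ia)$, by \eqref{eq:zeta}. Hence the estimate for this pair of functions follows from $|M|\le C\eta$. For the remaining terms we claim that
\begin{equation}\label{eq:dyadic}
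|\mathcal B(v_{Q_0},z_Q)|\le C\eta\,Q_0^{3/4}Q^{1/4}\|v_{Q_0}\|\|z_Q\|,\qquad\text{if }Q_0\le\min(Q,\tau^2).
\end{equation}
The same bound then holds with the roles of $v$ and $z$ exchanged, replacing $a$ by $-a$. Since $Q_0^{3/4}Q^{1/4}=(Q_0/Q)^{1/4}(Q_0Q)^{1/2}$, Schur's test completes the proof.

To prove \eqref{eq:dyadic} write $v=v_{Q_0}$ and $z=z_Q$. On the spectrum of $v$, the vector $\zeta=\xi+ia$ satisfies
\begin{equation}\label{eq:low}
|\zeta\cdot\zeta|\le Q_0,\qquad\sum_i|\zeta_i|/r_i\le Q_0,\qquad|\zeta|\le C\tau.
\end{equation}
Put $w_j:=(\partial_j-a_j)v$ and $Z_{ij}:=(\partial_i-a_i)w_j$. Integrating by parts,
\[
-\mathcal B(v,z)=\sum_{i,j}\int M_{ij}Z_{ij}\,\bar z+\sum_{i,j}\int(\partial_iM_{ij})\,w_j\,\bar z.
\]
By \eqref{eq:osc}, \eqref{eq:low} and Plancherel's theorem, the first sum is bounded by
\[
C(\eta Q_0+h\tau Q_0+h^2\tau^2r^{-2})\|v\|\|z\|\le C\eta Q_0\|v\|\|z\|.
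\]
Since $\|w_j\|\le C\tau\|v\|$ and $h\tau=\eta$, it remains to show that, for fixed $i$ and $w=w_j$,
\begin{equation}\label{eq:goal}
\Big|\int(\partial_iM)\,w\bar z\Big|\le ChQ_0^{1/2}(Q_0Q)^{1/4}\|w\|\|z\|.
\end{equation}

Take $\psi\in C_c^\infty(B_2)$ equal to one on $B_1$. Decompose $M=\sum_\kappa M_\kappa$, with $\kappa=1,2,4,\dots$, by means of the Fourier multipliers $\psi(T\theta)$ for $\kappa=1$ and $\psi(T\theta/\kappa)-\psi(2T\theta/\kappa)$ for $\kappa\ge2$. We have
\begin{equation}\label{eq:pieces}
[M_\kappa]_{Q_0}\le ChQ_0^{1/2}\kappa^{-1/2}.
\end{equation}
For $\kappa\ge2$ this follows from Lemma \ref{lem:holder}, because the convolution kernel has zero mean. For $\kappa=1$ it follows from $|M|\le Ch/r\le ChQ_0^{1/2}$.

The only frequencies $\theta$ of $M_\kappa$ which contribute to $\int(\partial_iM_\kappa)w\bar z$ have the form $\theta=\xi'-\xi$, with $\xi\in\supp\hat w$, $\xi'\in\supp\hat z$ and $|T\theta|\le2\kappa$. In particular $|\theta_i|\le2\kappa/r_i$ and $|\theta_i|\le2Qr_i$. The key point is a third constraint. Setting $\zeta=\xi+ia$ and $\zeta'=\xi'+ia$, by \eqref{eq:low} we have
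\[
|\theta|^2=\zeta'\cdot\zeta'-\zeta\cdot\zeta-2\zeta\cdot\theta\le2Q+4\kappa Q_0.
\]
Hence $|\theta_i|\le2\Lambda_\kappa$, where
\[
\Lambda_\kappa:=\min\big\{\kappa/r_i,\ Qr_i,\ (Q+\kappa Q_0)^{1/2}\big\}.
\]
On these frequencies $\partial_i$ coincides with the convolution, in the variable $x_i$, with a kernel of $L^1$ norm $C\Lambda_\kappa$. By \eqref{eq:pieces} and the translation invariance of the seminorm,
\[
\Big|\int(\partial_iM_\kappa)\,w\bar z\Big|\le ChQ_0^{1/2}\,\Lambda_\kappa\kappa^{-1/2}\,\|w\|\|z\|.
\]
Recall that $1/r_i\le Q_0^{1/2}$. Thus
\[
\Lambda_\kappa\kappa^{-1/2}\le C\begin{cases}\min\{\kappa^{1/2}Q_0^{1/2},\ \kappa^{-1/2}Q^{1/2}\}&\text{if }\kappa\le Q/Q_0,\\[1mm]
Q_0^{1/4}\,\big(\min\{\kappa^{1/2}/r_i,\ \kappa^{-1/2}Qr_i\}\big)^{1/2}&\text{if }\kappa>Q/Q_0.\end{cases}
\]
In the second case we took the geometric mean of the third bound in $\Lambda_\kappa$ with the minimum of the first two. Each of the two expressions on the right has maximum $(Q_0Q)^{1/4}$ over $\kappa>0$, and decays geometrically along dyadic $\kappa$ on both sides of its maximum point. Therefore $\sum_\kappa\Lambda_\kappa\kappa^{-1/2}\le C(Q_0Q)^{1/4}$, and \eqref{eq:goal} follows.
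\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $L_0:=\nabla_a\cdot\nabla_a$, whose symbol is $P(\xi)=-(\xi+ia)\cdot(\xi+ia)$. Clearly $\|L_0v\|_-\le\|v\|_+$. After the change of variables $T$, inequality \eqref{eq:hormander} reads
\[
\int\omega(\xi+ia)^2|\hat w|^2\d\xi\le C\int|P|^2|\hat w|^2\d\xi,\qquad\forall\,w\in C_c^\infty(E_3).
\]
Fix a non-zero $\chi\in C_c^\infty(B_1)$. For $\theta\in\R^n$ apply this to $\hat w(\xi)=\hat\chi(T(\xi-\theta))\hat v(\xi)$, which is admissible since $\supp v\subset E_2$. Multiply by $\omega(\theta+ia)^{-1}\det T$ and integrate in $\theta$. By \eqref{eq:temperate}, the integral
\[
\int|\hat\chi(T(\xi-\theta))|^2\,\omega(\theta+ia)^{-1}\det T\d\theta
\]
is comparable to $\omega(\xi+ia)^{-1}$. We obtain $\|v\|_+\le C\|L_0v\|_-$.

Finally $M=A-I$ on $E_2$, so Proposition \ref{prop:bilinear} gives $\|(L-L_0)v\|_-\le C\eta\|v\|_+$. The result follows for $\eta$ small.
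\end{proof}

\section{From local estimates to a Carleman inequality}\label{sec:carleman}
Here we prove the main analytic result of the paper.

\begin{theorem}[Carleman estimate for controlled metrics]\label{thm:carleman}
For every $\delta\in(0,1/2)$ there are $\eps,\tau_0,C>0$, depending only on $n$ and $\delta$, with the following property. Let $g$ be $\eps$-controlled in $B_3$, let $\mathbf e$ be a unit vector and let $\tau\ge\tau_0$. Then there is a convex function $\Phi$ on $\R^n$ such that $\Phi(0)=0$, the function $\Phi(x)-\tau\,\mathbf e\cdot x$ is $\delta\tau$-Lipschitz, and
\begin{equation}\label{eq:carleman}
\tau^3\|e^\Phi u\|^2+\tau\|e^\Phi\nabla u\|^2\le C\big(\|e^\Phi G\|^2+\tau^2\|e^\Phi F\|^2\big)
\end{equation}
whenever $u\in H^1$ and $F,G\in L^2$ are compactly supported in $B_1$ and $\dv(A\nabla u)=G+\dv F$.
\end{theorem}

We stress that the weight depends on $g$, and depends on $\tau$ in a non-linear way. It is provided by the next lemma.

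\begin{lemma}[Self-concordant regularization]\label{lem:weight}
Let $f$ be smooth, convex and $2\eps$-Lipschitz on $\R^n$, with $D^2f\ge\eps I/100$ in $B_3$, and let $h>0$. There is a smooth function $\varphi$ on $\R^n$ with positive definite Hessian $H$ such that the following hold, where $|V|_x:=H(x)(V,V)^{1/2}$, $E_s(x):=\{y:|y-x|_x<s\}$, and the constants depend only on $n$.
\begin{enumerate}[label=\roman*)]
\item $|\nabla\varphi|\le C\eps/h$ and $H\le C(\eps/h)^2I$.
\item If $y\in E_4(x)$, then $\frac12H(x)\le H(y)\le2H(x)$.
\item If $y\in E_4(x)$, then $|(\nabla f(y)-\nabla f(x))\cdot V|\le Ch|V|_x$ for all $V$.
\item If $h\le c\eps$, then $H\ge c(\eps/h)I$ in $B_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_h^*$ be the Legendre transform of $f/h$. It is bounded below, and it is finite on a convex set with non-empty interior contained in $\{|p|\le2\eps/h\}$. Define
\[
\varphi_0(x):=\log\int e^{p\cdot x-f_h^*(p)}\d p,\qquad\varrho_x(p):=e^{p\cdot x-f_h^*(p)-\varphi_0(x)}.
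\]
Then $\varrho_x$ is a log-concave probability density. Its mean, its covariance and its third centered moments are $\nabla\varphi_0(x)$, $D^2\varphi_0(x)$ and $D^3\varphi_0(x)$. It attains its maximum at $p=\nabla f(x)/h$. By \ref{B3} and affine invariance,
\begin{align}
|D^3\varphi_0(V,V,W)|&\le C\,D^2\varphi_0(V,V)\,D^2\varphi_0(W,W)^{1/2},\label{eq:third}\\
|(\nabla f/h-\nabla\varphi_0)\cdot V|&\le C\,D^2\varphi_0(V,V)^{1/2}.\label{eq:mode}
\end{align}
Set $\varphi:=K\varphi_0$, with $K=K(n)$ so large that \eqref{eq:third} gives $|D^3\varphi(x)(V,V,W)|\le\frac1{20}|V|_x^2|W|_x$. Item $i)$ follows from the size of the support of $\varrho_x$.

Let $W=y-x$ with $|W|_x<4$, and let $t\in[0,1]$. The function $t\mapsto1/|W|_{x+tW}$ is $\frac1{40}$-Lipschitz, so $|W|_{x+tW}\le8$. Hence $t\mapsto\log|V|^2_{x+tW}$ is $\frac25$-Lipschitz, which proves $ii)$. Integrating the Hessian we get $|(\nabla\varphi_0(y)-\nabla\varphi_0(x))\cdot V|\le C|V|_x$. Together with \eqref{eq:mode} at $x$ and at $y$, this gives $iii)$.

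For $iv)$, let $x\in B_2$, $|V|=1$ and $t:=\min(1,1/|V|_x)$. By $iii)$ with $y=x+tV$ we have $\eps t\le Ch|V|_x$. For $h\le c\eps$ this excludes $|V|_x\le1$, and so $|V|_x^2\ge c\eps/h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:carleman}]
\textsc{Step 1: reduction to smooth metrics.}
Extend the function $f$ in \eqref{eq:control} to a convex $\eps$-Lipschitz function on $\R^n$, and mollify both $f$ and $g$. Suppose that the theorem holds for the mollified metrics $g_j$, which are $\eps$-controlled in $B_2$, with weights $\Phi_j$. We have
\[
\dv(A_j\nabla u)=G+\dv\big(F+(A_j-A)\nabla u\big),\qquad(A_j-A)\nabla u\to0\ \text{ in }L^2.
\]
A subsequence of $\Phi_j$ converges locally uniformly, and \eqref{eq:carleman} passes to the limit. So we may assume that $g$ and $f$ are smooth and satisfy \eqref{eq:control} in $B_2$. Adding $\eps\sqrt{1+|x|^2}$ to $f$, we may also assume that Lemma \ref{lem:weight} applies.

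\medskip\noindent\textsc{Step 2: the weight and the local norms.}
We will choose $\eta$ small and $N$ large, both depending only on $n$. Apply Lemma \ref{lem:weight} with $h=\eta/\tau$ and set
\[
\Phi(x):=\tau\,\mathbf e\cdot x+N(\varphi(x)-\varphi(0)),\qquad\text{so that }D^2\Phi=NH.
\]
By $i)$ we can fix $\eps\le1/10$, depending on $n,\delta,\eta,N$, so that $N|\nabla\varphi|\le\delta\tau$ and $H\le\tau^2I/4$. By $iv)$, if $\tau_0$ is large then $E_4(x)\subset B_2$ for every $x\in B_{3/2}$.

Given such an $x$, make an affine change of variables which sends $x$ to the origin, $g(x)$ to $I$, and $H(x)$ to a diagonal matrix ${\rm diag}(r_i^{-2})$. This change is $2$-bi-Lipschitz, so $r_i\ge1/\tau$, and it maps $E_s(x)$ onto $E_s$. Replace $f$ by twice the difference between $f$ and its tangent plane at $x$. By $iii)$, all the assumptions of Section \ref{sec:local} hold with $C\eta$ in place of $\eta$ and with $a$ corresponding to $\nabla\Phi(x)$. We fix $\eta$ so that $C\eta=\eta_0$.

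Thus Theorem \ref{thm:local} applies around every $x\in B_{3/2}$. We transport the weight $\omega$ and the norms back to the original coordinates. In Steps 3 and 4 the constants depend only on $n$; in particular they do not depend on $N$ or $\eps$.

\medskip\noindent\textsc{Step 3: covering.}
Let $\sigma:=1/20$. Choose a maximal family of points $x_\alpha\in B_{3/2}$ such that the ellipsoids $E_{\sigma/20}(x_\alpha)$ are disjoint. By $ii)$ the ellipsoids $E_{\sigma/4}(x_\alpha)$ cover $B_{3/2}$. By $ii)$ and a volume comparison, each $E_2(x_\alpha)$ meets at most $C$ of the $E_2(x_\beta)$. Hence there are smooth functions $0\le\pi_\alpha\le1$, supported in $E_{\sigma/2}(x_\alpha)$, with $\sum_\alpha\pi_\alpha=1$ on $B_1$ and with derivatives of each order uniformly bounded with respect to $|\cdot|_{x_\alpha}$.

Let $\ell_\alpha$ be the affine function tangent to $\Phi$ at $x_\alpha$, and let $a_\alpha:=\nabla\Phi(x_\alpha)$. Denote by $\omega_\alpha$, $\|\cdot\|_{\alpha,\pm}$ and $L_\alpha=e^{\ell_\alpha}\dv A\nabla e^{-\ell_\alpha}$ the objects associated with $x_\alpha$. Write $\beta\sim\alpha$ if $E_\sigma(x_\beta)$ meets $E_{3/2}(x_\alpha)$. In this case $ii)$ gives $E_\sigma(x_\beta)\subset E_2(x_\alpha)$ and $x_\alpha\in E_3(x_\beta)$. We claim that
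\begin{equation}\label{eq:compare}
\|v\|_{\alpha,+}\le CN\|v\|_{\beta,+},\qquad\text{if }\beta\sim\alpha.
\end{equation}
Let $P_\alpha(\zeta):=\sum g^{ij}(x_\alpha)\zeta_i\zeta_j$. Since all norms on polynomials of degree at most two are equivalent, $\omega_\alpha(\zeta)$ is comparable to $\sup_\theta|P_\alpha(\zeta+\theta)|$, where $\theta\in\C^n$ ranges over the unit ball of the norm dual to $|\cdot|_{x_\alpha}$. Such $\theta$ satisfy $|\theta|\le\tau/2$. By $ii)$ the dual norm of $a_\alpha-a_\beta$ is at most $CN$. Applying \eqref{eq:symbol} and then \eqref{eq:temperate}, both with base point $x_\beta$, we get
\[
|P_\alpha(\xi+ia_\alpha+\theta)|\le C\omega_\beta(\xi+ia_\alpha+\theta)\le CN^2\omega_\beta(\xi+ia_\beta).
\]
This proves \eqref{eq:compare}.

\medskip\noindent\textsc{Step 4: gluing.}
Set $\mathcal I_\alpha:=\|e^{\ell_\alpha}\pi_\alpha u\|_{\alpha,+}$. Let $\chi_\alpha$ be a fixed smooth function of $|\cdot-x_\alpha|_{x_\alpha}$, equal to one on $E_1(x_\alpha)$ and supported in $E_{3/2}(x_\alpha)$. Put $\mathcal R_\alpha:=\chi_\alpha e^{\ell_\alpha}(G+\dv F)$. Then
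\[
L_\alpha(\chi_\alpha e^{\ell_\alpha}u)=\mathcal R_\alpha+\sum_{\beta\sim\alpha}[L_\alpha,\chi_\alpha](e^{\ell_\alpha}\pi_\beta u).
\]
The terms with $|x_\beta-x_\alpha|_{x_\alpha}\le1/2$ vanish, because $\chi_\alpha=1$ near $\supp\pi_\beta$. For the others, \eqref{eq:multiplier} and the upper bound in Theorem \ref{thm:local} give
\[
\|[L_\alpha,\chi_\alpha](e^{\ell_\alpha}\pi_\beta u)\|_{\alpha,-}\le C\|e^{\ell_\alpha-\ell_\beta}\,e^{\ell_\beta}\pi_\beta u\|_{\alpha,+}.
\]
For these $\beta$ and for $y\in E_\sigma(x_\beta)$ we have $|y-x_\alpha|_{x_\alpha}\ge2/5$. Since $D^2\Phi=NH$, by $ii)$
\[
(\ell_\alpha-\ell_\beta)(y)=(\Phi-\ell_\beta)(y)-(\Phi-\ell_\alpha)(y)\le N\sigma^2-\tfrac N4\big(\tfrac25\big)^2\le-\tfrac N{30}.
\]
Multiply $e^{\ell_\alpha-\ell_\beta}$ by a cut-off which equals one on $E_{\sigma/2}(x_\beta)$ and is supported in $E_\sigma(x_\beta)$. The derivatives of the product up to order $n+2$, measured with $|\cdot|_{x_\alpha}$, are at most $CN^{n+2}e^{-N/30}$. Using \eqref{eq:multiplier}, \eqref{eq:compare} and the lower bound in Theorem \ref{thm:local}, we arrive at
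\[
\mathcal I_\alpha\le C\|\chi_\alpha e^{\ell_\alpha}u\|_{\alpha,+}\le C\|\mathcal R_\alpha\|_{\alpha,-}+CN^{n+3}e^{-N/30}\sum_{\beta\sim\alpha}\mathcal I_\beta.
\]
Square and sum over the finitely many indices $\alpha$. If $N=N(n)$ is large enough the last term is absorbed, and
\begin{equation}\label{eq:glued}
\sum_\alpha\mathcal I_\alpha^2\le C\sum_\alpha\|\mathcal R_\alpha\|_{\alpha,-}^2.
\end{equation}

\medskip\noindent\textsc{Step 5: conclusion.}
From now on the constants may depend on $\delta$, and hence on $\eps$. By $iv)$ we have $1/r_i\ge c\tau^{1/2}$. Since $|a_\alpha|\ge\tau/2$, it follows that $\omega_\alpha(\xi+ia_\alpha)\ge c\tau^{3/2}$. With \eqref{eq:zeta} this gives
\[
\omega_\alpha(\xi+ia_\alpha)\ge c\tau^{-1/2}(|\xi|^2+\tau^2).
\]
On $E_2(x_\alpha)$ the functions $e^{\ell_\alpha}$ and $e^\Phi$ are comparable, and $|\nabla\chi_\alpha|+|a_\alpha|\le C\tau$. Therefore
\begin{align*}
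\mathcal I_\alpha^2&\ge c\tau^{-1/2}\big(\tau^2\|e^\Phi\pi_\alpha u\|^2+\|e^\Phi\nabla(\pi_\alpha u)\|^2\big),\\
\|\mathcal R_\alpha\|_{\alpha,-}^2&\le C\tau^{1/2}\big(\tau^{-2}\|e^\Phi G\|^2_{L^2(E_2(x_\alpha))}+\|e^\Phi F\|^2_{L^2(E_2(x_\alpha))}\big).
\end{align*}
Insert these bounds in \eqref{eq:glued}, use the bounded overlap and multiply by $\tau^{3/2}$. This gives \eqref{eq:carleman}.
\end{proof}

\section{Proof of the main theorems}\label{sec:final}
We first deduce from Theorem \ref{thm:carleman} that a solution cannot decay exponentially at a point.

\begin{prop}\label{prop:exp}
There is $\eps_1=\eps_1(n)>0$ with the following property. Let $g$ be $\eps_1$-controlled in $B_R$ and let $u\in H^1(B_R)$ satisfy \eqref{eq:coord}. If $\|u\|_{L^2(B_r)}=O(e^{-c/r})$ as $r\to0$, for some $c>0$, then $u=0$ in $B_{R/8}$.
\end{prop}

\begin{proof}
By scaling we assume $R=1$. Let $\psi(x):=|x|^{-1/2}$.

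\medskip\noindent\textsc{Step 1: a conformal change of variables.}
Consider the M\"obius map
\[
S(y):=\frac{y+\beta|y|^2e_1}{1+2\beta y_1+\beta^2|y|^2},\qquad\beta:=\frac58.
\]
It satisfies $S(0)=0$ and $DS(0)=I$. Writing $y=(y_1,y')$ we have, up to $O(|y|^3)$,
\[
S_1(y)=y_1+\beta(|y'|^2-y_1^2),\qquad\psi(e_1+y)=1-\tfrac12y_1+\tfrac38y_1^2-\tfrac14|y'|^2.
\]
Hence $\psi(e_1+y)=1-\frac12S_1(y)+\frac1{16}|y|^2+O(|y|^3)$. For a small fixed $b>0$, the conformal map $\Theta(z):=e_1+S^{-1}(2bz)$ sends $\overline{B_3}$ into $B_{1/2}(e_1)$ and satisfies
\begin{equation}\label{eq:touch}
\Psi(z):=\frac{\psi(\Theta(z))-1}b\ge-z_1+c_0|z|^2\quad\text{in }B_3,\qquad c_0:=b/8.
\end{equation}

Write $D\Theta=\lambda O$, with $\lambda>0$ and $O$ orthogonal. We claim that if $g$ is $\eps_1$-controlled in $B_2$, then $\tilde g:=O^{\sf T}(g\circ\Theta)O$ is $C\eps_1$-controlled in $B_3$. By mollification we may assume that $g$ and $f$ are smooth. Since $(\partial_WO)V\cdot OV=0$,
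\[
\partial_W\tilde g(V,V)=(\partial_{\lambda OW}g)(OV,OV)+2(g-I)\big((\partial_WO)V,OV\big).
\]
The last term is at most $C\eps_1|V|^2|W|$. Moreover $\partial_V^2(f\circ\Theta)\ge\lambda^2D^2f(OV,OV)-C\eps_1|V|^2$. Thus \eqref{eq:control} holds for $\tilde g$ with the convex function $C(f\circ\Theta+C\eps_1|z|^2)$, which proves the claim.

Furthermore $\dv(\lambda^{n-2}\tilde A\nabla(u\circ\Theta))=\lambda^n\dv(A\nabla u)\circ\Theta$. So $u\circ\Theta$ satisfies \eqref{eq:coord} for $\tilde g$, with constant $C(\Lambda+1)$. We choose $\eps_1$ so that Theorem \ref{thm:carleman} applies to $\tilde g$ with $\delta:=c_0/64$.

\medskip\noindent\textsc{Step 2: a maximum principle.}
Let $\sigma=\sigma(n)>0$ be small. For $s>0$ define
\[
m_s(x):=\|e^{s\psi}u\|_{L^2(B_{\sigma|x|}(x))},\qquad0<|x|\le1/2.
\]
This function is continuous and, by the decay assumption, tends to zero as $x\to0$. If it vanishes identically we are done. Otherwise it has a positive maximum. We claim that for $s$ large every maximum point $x$ satisfies $|x|>1/4$.

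Suppose that $|x|\le1/4$. Rescale and rotate so that $x$ becomes $e_1$; this preserves the control on $g$ and does not increase $\Lambda$. Then compose with $\Theta$. The function $s\psi$ becomes $\tau\Psi$ plus a constant, where $\tau:=bs|x|^{-1/2}\ge bs$. The ball $B_{|x|/2}(x)$ is covered by $C_\sigma$ balls $B_{\sigma|y|}(y)$ with $|y|\le1/2$. By maximality, a suitable multiple $w$ of the transformed function $u$ therefore satisfies
\begin{equation}\label{eq:normalized}
\|e^{\tau\Psi}w\|_{L^2(B_{C\sigma})}\ge1,\qquad\|e^{\tau\Psi}w\|_{L^2(B_3)}\le C_\sigma.
\end{equation}
Take $\chi\in C_c^\infty(B_1)$ equal to one on $B_{1/2}$. Apply Theorem \ref{thm:carleman}, with $\mathbf e=-e_1$, to the identity
\begin{equation}\label{eq:cutoff}
\dv(\tilde A\nabla(\chi w))=\chi\dv(\tilde A\nabla w)+\tilde A\nabla\chi\cdot\nabla w+\dv(w\tilde A\nabla\chi).
\end{equation}
For $\tau$ large in terms of $n$ and $\Lambda$, the contribution of $C(\Lambda+1)(|\chi w|+|\nabla(\chi w)|)$ is absorbed in the left-hand side. We obtain
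\[
\|e^\Phi w\|_{L^2(B_{1/2})}\le C\big\|e^\Phi(|w|+\tau^{-1}|\nabla w|)\big\|_{L^2(B_1\setminus B_{1/2})}\le C\|e^\Phi w\|_{L^2(B_2\setminus B_{1/4})}.
\]
The last step is the Caccioppoli inequality with the weight $e^\Phi$, which applies because $|\nabla\Phi|\le2\tau$.

By \eqref{eq:touch} and the choice of $\delta$, we have $\Phi\le\tau\Psi-c_0\tau/32$ in $B_2\setminus B_{1/4}$. On the other hand $\Phi\ge\tau\Psi-C\sigma\tau$ in $B_{C\sigma}$. Hence \eqref{eq:normalized} gives $e^{-C\sigma\tau}\le C_\sigma e^{-c_0\tau/32}$. This is false if $\sigma$ is small and $s$ is large, and the claim is proved.

\medskip\noindent\textsc{Step 3: conclusion.}
By Step 2, for all large $s$ we have $m_s\le\exp\big(s\sqrt{4/(1-\sigma)}\big)\|u\|_{L^2(B_1)}$. For $0<|x|\le1/8$ we also have $m_s(x)\ge\exp\big(s\sqrt{8/(1+\sigma)}\big)\|u\|_{L^2(B_{\sigma|x|}(x))}$. Letting $s\to\infty$ shows that $u=0$ near every such $x$.
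\end{proof}

At points where the coefficients satisfy a pointwise Lipschitz bound, the classical Carleman estimate for the flat Laplacian improves infinite order vanishing to exponential decay.

\begin{lemma}\label{lem:flat}
Let $A$ be bounded and uniformly elliptic near the origin, with $|A(y)-I|\le K|y|$ a.e. Let $u\in H^1$ satisfy \eqref{eq:coord} and vanish to infinite order at the origin. Then $\|u\|_{L^2(B_r)}=O(e^{-c/r})$ for some $c>0$.
\end{lemma}

\begin{proof}
For $\gamma\in\mathbb N+\frac12$, $\gamma>1$, set $\|w\|_\gamma^2:=\int|y|^{-2\gamma-n}|w|^2\d y$. If $w\in H^1$ is compactly supported in $\R^n\setminus\{0\}$ and $\Delta w=G+\dv F$, then
\begin{equation}\label{eq:flat}
\gamma\|w\|_\gamma+\||y|\nabla w\|_\gamma\le C\big(\gamma\||y|F\|_\gamma+\||y|^2G\|_\gamma\big).
\end{equation}
To see this, pass to the cylinder $\R\times\mathbb S^{n-1}$ by $t=\log|y|$, and let $\xi$ be the variable dual to $t$. On spherical harmonics of degree $k$, the operator $|y|^{2-\gamma}\Delta|y|^\gamma$ has symbol $(i\xi+\gamma-k)(i\xi+\gamma+k+n-2)$. Since $|\gamma-k|\ge\frac12$, its modulus is at least $c(\xi^2+\gamma^2+k^2)/\gamma$. So its inverse has norm at most $C\gamma$ from $H^{-1}$ to $H^1$, when these spaces are defined with the weight $\xi^2+\gamma^2+k^2$. This gives \eqref{eq:flat}.

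Apply \eqref{eq:flat} to $w=\chi(\cdot/R)u$, with $\chi$ as in \eqref{eq:cutoff} and $R$ small. No cut-off at the origin is needed in the limit, because $u$ and, by the Caccioppoli inequality, $\nabla u$ vanish there to infinite order. Write $\Delta w=\dv((I-A)\nabla w)+\dv(A\nabla w)$ and expand the last term as in \eqref{eq:cutoff}. If $\gamma R\le c_1$, with $c_1$ small depending on $n,K,\Lambda$, the contributions of $(I-A)\nabla w$ and of $\Lambda(|w|+|\nabla w|)$ are absorbed in the left-hand side. The remaining terms are supported in $B_R\setminus B_{R/2}$, and we get
\[
(R/4)^{-\gamma-n/2}\|u\|_{L^2(B_{R/4})}\le C(R/2)^{-\gamma-n/2}\|u\|_{H^1(B_R)}.
\]
It remains to choose $\gamma\in[c_1/R-1,c_1/R]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uc}]
Cover the regular set with countably many charts given by Theorem \ref{thm:control} with $\eps=\eps_1$. Let $\X_0$ be the set of points at which \eqref{eq:pointlip} holds in one of these charts. It has full measure.

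We first show that $u$ cannot vanish on a non-empty open set. Let $\mathcal R$ be the set of regular points of $\Omega$, which is dense in $\Omega$. By \ref{A1}, two regular points close to a given point of $\Omega$ are joined by a geodesic contained in $\mathcal R$. Since $\Omega$ is connected, so is $\mathcal R$. Let $\mathcal Z\subset\mathcal R$ be the relatively open set of points near which $u$ vanishes a.e. Let $x\in\mathcal R$ be in the closure of $\mathcal Z$, and work in a chart around $x$. For some small $R$ we can find $x'\in\mathcal Z$ with $|x-x'|<R/8$ and with $B_R(x')$ compactly contained both in the chart and in $\Omega$. Proposition \ref{prop:exp}, centered at $x'$, gives $x\in\mathcal Z$. Hence $\mathcal Z$ is also closed in $\mathcal R$. As $\mathcal R$ has full measure and $u\not\equiv0$, we conclude that $\mathcal Z=\emptyset$.

Next suppose that $u$ vanishes to infinite order at $x\in\X_0\cap\Omega$. After a linear change of variables which reduces $A(x)$ to the identity, Lemma \ref{lem:flat} applies. Going back to the chart, $\|u\|_{L^2(B_r(x))}=O(e^{-c/r})$ for some $c>0$. By Proposition \ref{prop:exp}, $u$ vanishes near $x$, which we have just excluded.

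Finally suppose that $\{u=0\}$ has positive measure, so that it has a density point $x\in\X_0\cap\Omega$. We argue as in \cite{dFG}. By the Caccioppoli and Sobolev inequalities there is $p>2$ such that $r^{-n/p}\|u\|_{L^p(B_r(x))}\le Cr^{-n/2}\|u\|_{L^2(B_{2r}(x))}$ for small $r$. By H\"older's inequality
\[
\|u\|_{L^2(B_r(x))}\le C\bigg(\frac{\hau^n(B_r(x)\cap\{u\ne0\})}{r^n}\bigg)^{\frac12-\frac1p}\|u\|_{L^2(B_{2r}(x))}.
\]
The factor in front of the last norm tends to zero as $r\to0$. Iterating, $u$ vanishes to infinite order at $x$, a contradiction.
\end{proof}

With unique continuation at hand, Courant's argument applies.

\begin{proof}[Proof of Theorem \ref{thm:courant} and Corollary \ref{cor:compact}]
Let $\mathcal W$ be $W_0^{1,2}(\Omega)$ in the Dirichlet case and $W^{1,2}(\Omega)$ in the Neumann case. Let $u$ be an eigenfunction of the $k$-th eigenvalue $\lambda_k$, and let $D$ be one of its nodal domains. It is open, since $\X$ is locally connected.

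We claim that $u_D:=u\mathbf 1_D$ belongs to $\mathcal W$, with $\nabla u_D=\mathbf 1_D\nabla u$. We may assume $u>0$ in $D$. For $s>0$, near each point of $\Omega$ the function $(u-s)^+\mathbf 1_D$ coincides either with $0$ or with $(u-s)^+$. Hence it is in $W^{1,2}(\Omega)$, with gradient $\mathbf 1_{D\cap\{u>s\}}\nabla u$. Letting $s\to0$ proves the claim in the Neumann case. In the Dirichlet case, take Lipschitz functions $\varphi_j$ compactly supported in $\Omega$ and converging to $u$ in $W^{1,2}$. The functions $\min(u_D,\varphi_j^+)$ are compactly supported in $\Omega$, are bounded in $W^{1,2}$ and converge to $u_D$ in $L^2$. So $u_D\in W^{1,2}_0(\Omega)$.

Testing the equation with $u_D$ gives $\int|\nabla u_D|^2=\lambda_k\int u_D^2$. Suppose that $u$ has $k+1$ distinct nodal domains $D_1,\dots,D_{k+1}$. Some non-zero linear combination $w$ of $u_{D_1},\dots,u_{D_k}$ is orthogonal to the first $k-1$ elements of an orthonormal basis of eigenfunctions. Its Rayleigh quotient equals $\lambda_k$, so $w$ is itself an eigenfunction. But $w$ vanishes on the open set $D_{k+1}$, contradicting Theorem \ref{thm:uc}. This proves Theorem \ref{thm:courant}.

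Corollary \ref{cor:compact} is the case $\Omega=\X$ of Theorems \ref{thm:uc} and \ref{thm:courant}.
\end{proof}

\end{document}
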